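# On smooth cocycles with a prescribed Mackey range and ergodic flows on amenable covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed connected manifold of dimension at least $3$, $G$ a Lie group or a countable group, and $P\to M$ a connected principal $G$-bundle. It is shown that every ergodic amenable action of $G$ is the Mackey range of a $C^\infty$ equivariant flow on $P$ covering a volume preserving flow on $M$. In particular, a regular cover of $M$ carries an ergodic lift of a smooth volume preserving flow if and only if its deck group is amenable. On a surface with four additional marked points, the generic measured foliation lifts ergodically to any given amenable cover. Hence a locally compact second countable group admits an ergodic step cocycle over an interval exchange if and only if it is amenable and topologically finitely generated.

## 0. Introduction

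Let $G$ be a locally compact second countable group with a left Haar measure $\lambda_G$, and let $T$ be an ergodic nonsingular transformation of a standard probability space $(X,\mu)$. A measurable map $\varphi:X\to G$, called a *cocycle*, defines the *skew product*
$$T_\varphi(x,g):=(Tx,\varphi(x)g)$$
on $(X\times G,\mu\times\lambda_G)$. Right translations commute with $T_\varphi$, so $G$ acts on the space of ergodic components of $T_\varphi$. This action is the *Mackey range* of $\varphi$. The cocycle is *ergodic* if $T_\varphi$ is ergodic, that is, if the Mackey range is a point. The same terms are used for flows and equivalence relations.

In the measurable category the possible ranges are known. They are exactly the ergodic actions that are amenable in the sense of Zimmer ([Zi], [GoSi2], [AdElGi]). In particular, $G$ admits an ergodic cocycle if and only if it is amenable ([He], [GoSi1]). The general existence proofs use orbit equivalence and give no regularity. One would like to know whether amenability remains the only obstruction for the cocycles that occur in geometry, which are bounded and usually smooth or piecewise constant.

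Positive answers are known for special classes of groups.

- Bounded ergodic cocycles were constructed by Aaronson and Weiss [AaWe] for probability preserving $\mathbb Z^n$-actions and closed subgroups of $\mathbb R^d$. Danilenko [Da] extended this to nonsingular actions of amenable groups and compactly generated [FIA]-groups.
- Smooth ergodic cocycles over particular bases go back to [He] and [Ne]. Brémont [Br] treats some nilpotent and solvable groups of triangular matrices.
- Step cocycles over interval exchanges describe flows on periodic translation surfaces. Ergodicity of typical abelian covers is proved in [RaTr] and, for half-translation surfaces, by Berk and Lanneau [BeLa].
- Nonabelian covers with ergodic flows come from the work of Hooper on translation flows [Ho] and of Kaimanovich on horocycle flows [Ka]. These criteria rest on the Liouville property, which fails for amenable groups such as $(\mathbb Z/2\mathbb Z)\wr\mathbb Z^3$ [KaVe].

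We show that there is no further obstruction in the smooth category, even for the whole Mackey range, and even when the manifold and the bundle are fixed in advance.

Let $M$ be a closed connected $C^\infty$ manifold with a smooth positive density $\operatorname{vol}$. Let $G$ be a second countable Lie group; countable discrete groups are included. Let $p:P\to M$ be a smooth principal $G$-bundle with $P$ connected. A Lie group occurs in this way, for some $M$, exactly when it is compactly generated. By a *$G$-flow* we mean a $C^\infty$ flow on $P$ that commutes with $G$ and projects to a volume preserving flow on $M$. A Borel section of $P$ with relatively compact image turns a $G$-flow into a skew product with a bounded cocycle. Our main result is the following.

**Theorem 0.1.** *Let $\dim M\ge3$. An ergodic nonsingular action of $G$ is the Mackey range of a $G$-flow on $P$ if and only if it is amenable. The flow can be chosen so that for a.e. $t\in\mathbb R$ its time-$t$ diffeomorphism has the same Mackey range.*

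For trivial $G$ this is Anosov's theorem on the existence of smooth ergodic flows [An]. Taking for $P$ a cover or a trivial bundle, we obtain the next statement.

**Corollary 0.2.** *Let $\dim M\ge 3$.*

1. *A connected regular cover of $M$ carries an ergodic lift of a smooth volume preserving flow on $M$ if and only if its deck group is amenable.*
2. *If $G$ is a connected Lie group, then every ergodic amenable $G$-action is the Mackey range of a $C^\infty$ cocycle $M\to G$ over an ergodic volume preserving $C^\infty$ diffeomorphism of $M$.*

For example, every ergodic nonsingular flow is the Mackey range of a smooth real function on $S^3$. Every ergodic nonsingular $\mathbb Z^3$-action, of any type and any entropy, is the action by translations on the ergodic components of a smooth periodic divergence free vector field on $\mathbb R^3$.

The restriction on the dimension is necessary, since an area preserving flow on $\mathbb R^2$ preserves its stream function. For surfaces there is a substitute in terms of foliations.

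Let $\Sigma$ be a closed connected oriented surface. Let $Z\subset\Sigma$ be a finite set, possibly empty, such that $\Lambda:=\pi_1(\Sigma\setminus Z)$ is nontrivial. Let $G$ now be any locally compact second countable group and $\rho:\Lambda\to G$ a homomorphism with dense image. It defines a flat $G$-bundle over $\Sigma\setminus Z$, which is a regular cover if $G$ is discrete. Mark a set $O\subset\Sigma\setminus Z$ of four more points. Denote by $\mathcal{PMF}$ the sphere of projective measured foliations on $\Sigma^\circ:=\Sigma\setminus(Z\cup O)$.

Each $\mathcal F\in\mathcal{PMF}$ is the vertical foliation of a quadratic differential whose poles are simple and lie in $Z\cup O$. The orientation double cover of this differential is a translation surface. We call $\mathcal F$ *$\rho$-ergodic* if the vertical flow on this surface has an ergodic lift to the pulled back flat bundle. This implies that the lift of $\mathcal F$ itself is ergodic.

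**Theorem 0.3.** *If $G$ is amenable, then the $\rho$-ergodic foliations form a residual subset of $\mathcal{PMF}$. If $G$ is not amenable, there are none.*

Some marked points are needed, as the cover $\mathbb R^2\to\mathbb T^2$ shows. In contrast with [BeLa], genericity is meant in the sense of Baire.

**Corollary 0.4.** *For a locally compact second countable group $G$, the following are equivalent:*

1. *$G$ is amenable and has a dense finitely generated subgroup;*
2. *there are an exchange $T$ of finitely many intervals and a $G$-valued step function $\varphi$ such that $T_\varphi$ is ergodic.*

*Moreover, every finitely generated amenable group is the deck group of an unbranched cover of a compact translation surface with ergodic vertical flow. This cover also carries an ergodic lift of a real analytic area preserving flow.*

In [AaWe] and [Da] the base dynamics is given. Here the geometry is given and the base dynamics is constructed. This cannot be avoided, because a flow has only one lift to a cover.

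To prove Theorem 0.1 we describe an amenable action by a labelled Bratteli diagram, that is, by a matrix-valued random walk in the sense of [CoWo] and [AdElGi]. Each vertex of the diagram becomes a closed flux tube in $M$, and each edge becomes a crossing of two tubes. The sum of the tube fields then performs a cutting and stacking construction exactly (compare the geometric models in [ArOrWe]). The flux of each tube is chosen after its shape, as in the Anosov–Katok method [AnKa], and this gives smoothness.

On a surface there is no room for such tubes. We use Dehn twists instead, and each round of twisting supplies only a random walk step with two values. The Lie product formula shows that such steps suffice for every amenable group.

## 1. Mackey ranges and measured foliations

### Mackey ranges

We will use two facts.

**(Fa1)** The Mackey range of a cocycle of an ergodic transformation or flow is amenable. The action of $G$ on a point is amenable if and only if $G$ is amenable [Zi]. Conversely, every ergodic amenable action of $G$ is the Mackey range of a cocycle of an ergodic hyperfinite nonsingular equivalence relation ([GoSi2], [AdElGi]).

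**(Fa2)** If a nonsingular flow is conservative, then for a.e. $t$ its time-$t$ map has the same invariant sets (mod 0) as the flow.

We recall why (Fa2) holds. For a conservative ergodic flow, the cocycle $(t,x)\mapsto t$ is not a coboundary. By [MoSc], a real cocycle is a coboundary if its composition with every character is one. Hence the $L^\infty$-eigenvalues of the flow form a proper Borel subgroup of $\mathbb R$, which is a null set. The time-$t$ map is ergodic unless $n/t$ is an eigenvalue for some integer $n\ne0$. The general case follows from the ergodic decomposition and Fubini's theorem.

From now on $X:=\{0,1\}^{\mathbb N}$ and $\mu$ is the uniform Bernoulli measure. Let $\mathcal R_k$ be the relation "$x_j=x_j'$ for all $j>k$", and let $\mathcal R:=\bigcup_k\mathcal R_k$. The skew product of a cocycle $\alpha:\mathcal R\to G$ is the relation $(x',g)\sim(x,\alpha(x,x')g)$ on $X\times G$.

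### Coding of measured foliations

Fix an ideal triangulation of $\Sigma^\circ$. Its dual graph $\mathcal G$ is a deformation retract of $\Sigma^\circ$. Let $\Omega$ be the compact space of two-sided infinite edge paths in $\mathcal G$ without backtracking, and let $T$ be the shift on $\Omega$.

Let $\widetilde{\mathcal G}$ be the preimage of $\mathcal G$ in the universal cover of $\Sigma\setminus Z$, and let $\widetilde\Omega$ be the corresponding space of paths. The points of $O$ are filled in here, so $\widetilde{\mathcal G}$ is not a tree. The group $\Lambda$ acts on $\widetilde\Omega\times G$ by $\gamma(\omega,g):=(\gamma\omega,\rho(\gamma)g)$. Choosing a lift of each vertex of $\mathcal G$, we identify the quotient with $\Omega\times G$. The shift then induces a skew product $T_\varphi$ with $\varphi:\Omega\to G$ locally constant.

An oriented nonsingular leaf of $\mathcal F$, pulled tight, gives a $T$-orbit in $\Omega$. The transverse measure thus gives a $T$-invariant probability $m_{\mathcal F}$ on $\Omega$, the normalized geodesic current of $\mathcal F$. It is invariant under reversal of paths. If $\mathcal F$ is the class of a simple closed curve $a$, then $m_a$ is equidistributed on the two periodic orbits given by the two orientations of $a$. We denote their period by $|a|$. The following facts are standard ([FaLaPo], [Le], [Bo]).

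**(Fa3)** The map $\mathcal F\mapsto m_{\mathcal F}$ is a topological embedding for the weak topology. If $m_{\mathcal F}$ has no atoms, then $\mathcal F$ is $\rho$-ergodic if and only if $T_\varphi$ is ergodic for $m_{\mathcal F}\times\lambda_G$.

Indeed, in the absence of atoms the tightening of leaves is one-to-one a.e. Both properties then say that $\pi_1(\Sigma^\circ)$ acts ergodically on the product of $G$ with the space of oriented leaves in the universal cover of $\Sigma^\circ$.

**(Fa4)** The orbit of any essential nonperipheral simple closed curve under the group generated by Dehn twists is dense in $\mathcal{PMF}$.

## 2. Auxiliary lemmas

### A labelled Bratteli diagram

The first lemma is a convenient form of the known description of amenable actions by matrix-valued random walks.

**Lemma 2.1.** *Let $Y$ be an ergodic amenable $G$-space. There are integers $0=n_0<n_1<\cdots$ and maps $\xi_k:X\to G$, $k\ge1$, with the following properties. Each $\xi_k(x)$ depends only on $x_k,\dots,x_{n_k}$. If $f_k:=\xi_k\cdots\xi_1$, then the cocycle*
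$$\alpha(x,x'):=f_k(x)^{-1}f_k(x'),\qquad (x,x')\in\mathcal R_k,\tag{2-1}$$
*has Mackey range $Y$.*

*Proof.* By (Fa1), $Y$ is the Mackey range of a cocycle of an ergodic hyperfinite relation $\mathcal T$. Multiply $\mathcal T$ by a hyperfinite relation of type III$_1$ and take the Maharam extension of the product. The result is hyperfinite and preserves a $\sigma$-finite measure. Each fibre over the space of $\mathcal T$ carries the Maharam extension of the III$_1$ relation, which is ergodic. Hence the new relation is ergodic, and the pulled back cocycle still has Mackey range $Y$. Restriction to a set of finite positive measure does not change the Mackey range. By Dye's theorem, $Y$ is therefore the Mackey range of a cocycle $\beta$ of $(\mathcal R,\mu)$.

Let $x^{(k)}$ be the point $x$ with its first $k$ coordinates replaced by zeros. Put
$$h_k(x):=\beta(x^{(k)},x),\qquad \eta_k(x):=\beta(x^{(k)},x^{(k-1)}).$$
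Then $h_k=\eta_kh_{k-1}$, the map $\eta_k$ depends only on $x_k,x_{k+1},\dots$, and $\beta(x,x')=h_k(x)^{-1}h_k(x')$ on $\mathcal R_k$.

Fix a complete metric for convergence in measure of maps $X\to G$. Let $f_0:=1$, and suppose that $\xi_1,\dots,\xi_{k-1}$ are chosen. If $\xi_k$ tends to $\eta_k$ in measure, then
$$q_k:=f_k^{-1}h_k=f_{k-1}^{-1}\xi_k^{-1}\eta_kh_{k-1}$$
tends to $q_{k-1}$. So we can choose $n_k>n_{k-1}$ and a function $\xi_k$ of $x_k,\dots,x_{n_k}$ such that $q_k$ is within $2^{-k}$ of $q_{k-1}$.

A subsequence of $(q_k)$ converges a.e. to some $q$. On $\mathcal R_k$ we have $\alpha(x,x')=q_k(x)\beta(x,x')q_k(x')^{-1}$. Passing to the limit, we see that $\alpha$ is cohomologous to $\beta$. ∎

We attach a diagram to these data. Its vertices and edges of level $k$ are
$$V_k:=\{0,1\}^{\{k+1,\dots,n_k\}}\ \ (k\ge0),\qquad E_k:=\{0,1\}^{\{k,\dots,n_k\}}\ \ (k\ge1).$$
An edge $e\in E_k$ goes from its restriction in $V_{k-1}$ to its restriction in $V_k$, and it carries the label $\xi_k(e)$. The set $V_0$ is a singleton. Exactly $m_k:=2^{n_k-n_{k-1}}$ edges leave each vertex of $V_{k-1}$, and exactly two edges enter each vertex of $V_k$. Infinite paths from $V_0$ correspond to points of $X$, and the uniform choice of outgoing edges corresponds to $\mu$.

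### Crossing tubes

Let $P\to M$ be as in Theorem 0.1. Put $d:=\dim M-1\ge2$ and $Q:=[-1,1]^d$. Let $i_k\in\{1,\dots,d\}$ be congruent to $k$ modulo $d$.

For each vertex $a$ take a long circle $C_a=\mathbb R/L_a\mathbb Z$. Mark on it the following points, in this cyclic order and at mutual distances at least $10$:

- the point $0$;
- a point $s_e$ for each edge $e$ leaving $a$;
- a point $t_e$ for each edge $e$ entering $a$.

Smooth maps on $Q\times C_a$ are understood to be defined on a neighborhood of this set in $\mathbb R^d\times C_a$.

**Lemma 2.2.** *There are smooth maps $\tau_a:Q\times C_a\to P$, one for each vertex $a$, with the following properties.*

*(a) The map $p\circ\tau_a$ is an embedding. Its image $B_a$ will be called a tube.*

*(b) If $e\in E_k$ goes from $a$ to $b$ and $i=i_k$, then*
$$\tau_a(y,s_e+r)=\tau_b(y',t_e+y_i)\,\xi_k(e)\tag{2-2}$$
*for all $(y,r)$ in a neighborhood of $Q\times[-1,1]$. Here $y_i'=r$ and $y_j'=\pm y_j$ for $j\ne i$, with signs depending only on $e$ and $j$. The set $D_e:=p\tau_a(Q\times[s_e-1,s_e+1])$ will be called a crossing.*

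*(c) For $a\ne b$, the set $B_a\cap B_b$ is the union of the crossings of the edges that join $a$ and $b$.*

*(d) The union of all tubes has full volume in $M$.*

*Proof.* We proceed by induction on the level. The tube of level $0$ is a small solid torus in a ball over which $P$ is trivial. Denote by $K_k$ the union of the tubes of level at most $k$, and suppose that $K:=K_{k-1}$ has been constructed.

We first claim that *every path in $M$ with ends outside $K$ is homotopic, with fixed ends, to a path outside $K$*. Remove the path from the tubes one at a time, in the order of their levels. Given a tube $B_b$, first move the path slightly off its core, which has codimension $d\ge2$. Then push the path radially out of $B_b$, inside a slightly larger tube. By (b) and (c), the earlier tubes meet this larger tube in sets of the form
$$\{(y',t):\ |t-t_e|\le1,\ |y_j'|\le1\text{ for all }j\neq i\}.$$
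An outward radial motion of $y'$ cannot enter such a set. This proves the claim. In particular, $M\setminus K$ is connected. By homotopy lifting, the claim also holds for $P$ and $p^{-1}K$.

Let $b\in V_k$. Formula (2-2) prescribes the core $t\mapsto\tau_b(0,t)$ on two short segments, one for each edge entering $b$. The ends of these segments lie outside $p^{-1}K$. Since $P$ is connected, the claim allows us to join the segments by two paths outside $p^{-1}K$ so that the resulting loop is null-homotopic in $P$. Do this for all $b\in V_k$. Since $\dim M\ge3$, after a small perturbation of the joining paths the loops project to disjoint smoothly embedded circles.

Each of these circles is null-homotopic, so its normal bundle is orientable. Formula (2-2) prescribes a normal framing along its two special segments. As $d\ge2$, there is a sign at our disposal in (2-2). We choose it so that the two framings define the same orientation. They then extend to a framing of the whole circle.

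Thicken the circles to thin disjoint tubes that widen to the prescribed shape in small neighborhoods of their crossings. Each new tube deformation retracts onto the union of its core and its two crossings. Hence the section of $P$ given on the core and near the crossings extends smoothly over the tube. This gives (a)–(c) up to level $k$.

Finally, choose finitely many disjoint closed balls in $M\setminus K$ that cover at least half of its volume. Since $M\setminus K$ is connected, a compactly supported isotopy of $M\setminus K$ moves these balls into a new tube. Using a connection, lift the inverse isotopy to bundle automorphisms of $P$, and apply it to all $\tau_b$, $b\in V_k$. Nothing changes near $K$, so (a)–(c) persist. Now
$$\operatorname{vol}(M\setminus K_k)\le\tfrac12\operatorname{vol}(M\setminus K_{k-1}),$$
which gives (d). ∎

Fix an even function $\psi\in C^\infty(\mathbb R)$ that is positive on $(-1,1)$, vanishes elsewhere and has integral $1$. Put $\Psi(y):=\int_{-1}^y\psi$. Over $B_a$ we use the coordinates $(y,s,g)\mapsto\tau_a(y,s)g$, and we write $\operatorname{vol}=J_a\,dy\,ds$. Define
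$$W_a:=J_a^{-1}\psi(y_1)\cdots\psi(y_d)\,\partial_s$$
over $B_a$, and $W_a:=0$ elsewhere. This is a smooth $G$-invariant vector field on $P$, and its projection to $M$ is divergence free.

Invariant vector fields are sections of the vector bundle $TP/G$ over $M$. Fix increasing $C^k$-norms on the space of these sections. Choose successively integers $N_k$ divisible by $2m_k$ and so large that
$$\epsilon_k\sum_{a\in V_k}\|W_a\|_{C^k}\le2^{-k},\qquad\text{where }\epsilon_k:=(N_1\cdots N_k)^{-1}.$$
Put $\epsilon_0:=1$. The series
$$W:=\sum_{k\ge0}\epsilon_k\sum_{a\in V_k}W_a\tag{2-3}$$
converges in $C^\infty$, and $W$ generates a $G$-flow.

Consider a point $\tau_a(y,s)g$ with $y\in(-1,1)^d$. Its *state* in the tube $B_a$ is the pair $(u,g)$, where $u_j:=\Psi(y_j)\in(0,1)$. Between crossings, an orbit moves forward along its tube and keeps its state.

**Lemma 2.3.** *Let $e\in E_k$ go from $a$ to $b$, and put $i:=i_k$, $N:=N_k$. Suppose that an orbit arrives at $D_e$ in a state $(u,g)$ with all $u_j$ irrational.*

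*(i) If it arrives along $B_a$ and $u_i<1-1/N$, then it goes on along $B_a$. The only change of state is that $u_i$ increases by $1/N$.*

*(ii) If it arrives along $B_a$ and $u_i>1-1/N$, then it goes on along $B_b$ in the state $(u',\xi_k(e)g)$. Here $u_i'=N(1-u_i)$, and for $j\neq i$, $u_j'$ equals $u_j$ or $1-u_j$ according to the sign in (2-2).*

*(iii) If it arrives along $B_b$, then after a finite time spent over $K_{k-1}$ it leaves $D_e$ along $B_b$ in the same state $(u,g)$.*

*Proof.* Only $W_a$ and $W_b$ contribute to $W$ over $D_e$. The change of coordinates in (2-2) is a signed permutation in the base and a constant translation in the fibre. Therefore, in the coordinates $(y,r,g)$ of the tube $B_a$, the field $W$ along our orbit is a positive multiple of
$$\psi(y_i)\,\partial_r+N^{-1}\psi(r)\,\partial_{y_i}.$$
Thus $g$ and the $y_j$ with $j\ne i$ are constant. So is $u_i-v/N$, where $v:=\Psi(r)$.

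In the square with coordinates $(u_i,v)$ the orbit is a straight segment. By irrationality it avoids the corners, which are the only zeros of the displayed field. Hence it is traversed in finite time. The tube $B_a$ enters the square at $v=0$ and leaves it at $v=1$. The tube $B_b$ enters at $u_i=0$ and leaves at $u_i=1$, and $v$ is its $i$-th state coordinate. This gives (i) and (ii).

We prove (iii) by induction on $k$. Let $v$ be the $i$-th state coordinate in $B_b$ on arrival. The orbit leaves the square along $B_a$ with $u_i=(1-v)/N$. By the induction hypothesis, the crossings of the edges entering $a$ do not affect its state; for $k=1$ there are none.

Number the subsequent arrivals at crossings of edges leaving $a$ by $\ell=1,2,\dots$. By (i), at the $\ell$-th arrival $u_i=(\ell-v)/N$. So the orbit goes on along $B_a$ for $\ell<N$, and (ii) applies for $\ell=N$. These $m_k$ crossings are visited cyclically and $m_k$ divides $N$. Hence the $N$-th one is $D_e$ again. The orbit leaves it along $B_b$ with $i$-th coordinate $N(1-u_i)=v$. The changes of the other coordinates and of $g$ at the exit are inverse to those at the entrance. ∎

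### Twisting curves

We pass to the setting of Theorem 0.3. Let $\mathcal A$ be the set of simple closed curves in $\Sigma^\circ$ that bound a disk in $\Sigma\setminus Z$ containing exactly two points of $O$. This set is invariant under Dehn twists, so it is dense in $\mathcal{PMF}$ by (Fa4).

Every lift $\tilde a$ of a curve $a\in\mathcal A$ to the universal cover of $\Sigma\setminus Z$ is closed. Its two orientations give two periodic orbits of length $|a|$ in $\widetilde\Omega$. Let $\nu^+_{\tilde a}$ and $\nu^-_{\tilde a}$ be the uniform probabilities on these orbits. The measure $\nu_{\tilde a}:=\frac12(\nu^+_{\tilde a}+\nu^-_{\tilde a})$ projects to $m_a$.

Denote by $\mathcal K$ the set of probabilities $\nu$ on $\widetilde\Omega$ for which there are lifts $\tilde a_n$ of curves from $\mathcal A$ with $\nu^+_{\tilde a_n}\to\nu$ and $\nu^-_{\tilde a_n}\to\nu$ weakly. This set is closed.

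We call two curves from $\mathcal A$ *linked* if they meet transversally in exactly two points and each of the four complementary regions contains a point of $O$. Linked curves form no bigon in $\Sigma^\circ$. The union of their two disks is a disk, so a lift of one of the curves meets exactly one lift of the other.

**Lemma 2.4.** *Let $a_1,\dots,a_r\in\mathcal A$ be disjoint and pairwise nonisotopic, and let $c\in\mathcal A$ be linked with each of them. Let $\tilde c$ be a lift of $c$, and let $\tilde a_j$ be the lift of $a_j$ that meets $\tilde c$. For $\mathbf n=(n_1,\dots,n_r)$, let $c(\mathbf n)$ be obtained from $c$ by $n_j$ Dehn twists about each $a_j$. Suppose that all $n_j\to\infty$ and $n_j|a_j|/\sum_ln_l|a_l|\to t_j$. Then for suitable lifts,*
$$\nu^{\pm}_{\tilde c(\mathbf n)}\to\sum_jt_j\nu_{\tilde a_j}.$$

*Proof.* The curve $c(\mathbf n)$ is freely homotopic in $\Sigma^\circ$ to the loop that follows $c$ and makes $n_j$ turns around $a_j$ at each intersection with $a_j$. The curve $c$ crosses $a_j$ once inward and once outward. Hence the two series of turns around $a_j$ have opposite directions. This loop has a closed lift that follows $\tilde c$ and turns around the curves $\tilde a_j$.

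Retract the loop to $\mathcal G$. We get a cyclic concatenation of $2r$ long periodic blocks and $2r$ connecting paths that do not depend on $\mathbf n$. Lift it to the tree covering $\mathcal G$.

As there are no bigons, a lift of $c$ to the universal cover of $\Sigma^\circ$ meets each lift of $a_j$ at most once [FaMa, §1.2]. Since the $a_j$ are also simple and nonisotopic, consecutive blocks lie on distinct axes in the tree. Two distinct axes of elements of the free group $\pi_1(\mathcal G)$ overlap in a bounded set. Up to deck transformations, only $2r$ pairs of consecutive axes occur, and these pairs do not depend on $\mathbf n$.

Therefore only a bounded number of edges cancel when the loop is pulled tight. Apart from a bounded number of edges, the tight lift to $\widetilde{\mathcal G}$ consists of $n_j$ turns around $\tilde a_j$ in each of the two directions, for $j=1,\dots,r$. The assertion follows. ∎

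**Lemma 2.5.** *The set $\mathcal K$ contains $\nu_{\tilde a}$ for every lift $\tilde a$ of a curve $a\in\mathcal A$. If $\nu\in\mathcal K$, $\gamma\in\Lambda$ and $0<t<1$, then $(1-t)\nu+t\,\gamma\nu\in\mathcal K$.*

*Proof.* We first split $a$ into two curves. Let $O=\{o_1,\dots,o_4\}$, with $o_1$ and $o_2$ in the disk bounded by $a$. Join $o_1$ to $o_3$ and $o_2$ to $o_4$ by disjoint arcs in $\Sigma\setminus Z$, each crossing $a$ once. The boundaries $c_1,c_2$ of thin neighborhoods of these arcs belong to $\mathcal A$ and are linked with $a$.

Twist both of them $n$ times about $a$. We obtain curves $a_{1,n},a_{2,n}\in\mathcal A$ that bound disjoint disks $\Delta_1,\Delta_2$. They are not isotopic, because $\Sigma\setminus Z$ is not a sphere. By Lemma 2.4 they have lifts with
$$\nu^\pm_{\tilde a_{j,n}}\to\nu_{\tilde a}\quad\text{as }n\to\infty,\qquad j=1,2.\tag{2-4}$$
In particular, $\nu_{\tilde a}\in\mathcal K$.

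We now fix $n$ and merge the two curves with a displacement $\gamma$. Take a simple arc in $\Sigma\setminus Z$ from a marked point of $\Delta_1$ to a marked point of $\Delta_2$. We require that it cross each $\partial\Delta_j$ once and avoid the other marked points. Its lift that starts inside $\tilde a_{1,n}$ ends in some lift of $\Delta_2$.

The group $\pi_1(\Sigma\setminus(Z\cup\Delta_1))$ maps onto $\Lambda$. Drag $\Delta_2$ along a suitable loop, by an isotopy of $\Sigma$ that fixes $Z\cup\Delta_1$ and returns $\Delta_2$ to itself pointwise. The image of the arc has the same properties as before, and we can arrange that its lift ends inside $\gamma\tilde a_{2,n}$.

The boundary of a thin neighborhood of the new arc belongs to $\mathcal A$ and is linked with both $a_{1,n}$ and $a_{2,n}$. Lemma 2.4 with the weights $1-t$ and $t$ gives
$$(1-t)\nu_{\tilde a_{1,n}}+t\,\gamma\nu_{\tilde a_{2,n}}\in\mathcal K.$$
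Since $\mathcal K$ is closed, (2-4) yields $(1-t)\nu_{\tilde a}+t\,\gamma\nu_{\tilde a}\in\mathcal K$. Every $\nu\in\mathcal K$ is a limit of measures of the form $\nu_{\tilde a}$, so the lemma follows. ∎

The group $\Lambda$ acts isometrically on $L^1(G)$ by $(\gamma v)(g):=v(\rho(\gamma)^{-1}g)$. We extend this action to the convolution algebra $\ell^1(\Lambda)$. A probability of the form $(1-t)\delta_1+t\delta_\gamma$ with $0<t<1$ will be called *elementary*.

**Lemma 2.6.** *Let $G$ be amenable, let $v\in L^1(G)$ have integral $0$, and let $\epsilon>0$. Then there is a finite convolution $\kappa$ of elementary probabilities with $\|\kappa v\|_1<\epsilon$.*

*Proof.* By the Glicksberg–Reiter theorem [Gr, §3.7], the closed convex hull of the left translates of $v$ contains $0$. Since $\rho(\Lambda)$ is dense, there is a finitely supported probability $\sigma$ on $\Lambda$ with $\|\sigma v\|_1<\epsilon/2$.

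For $s>0$ we have $e^{s(\sigma-\delta_1)}=e^{-s}\delta_1+\kappa'*\sigma$ with $\|\kappa'\|_1\le1$. Hence $\|e^{s(\sigma-\delta_1)}v\|_1<\epsilon$ for some large $s$. Order the support of $\sigma$ arbitrarily, and for $n>s$ put
$$\kappa_n:=\prod_{\gamma\in\operatorname{supp}\sigma}\Big(\delta_1+\frac{s\sigma(\gamma)}n(\delta_\gamma-\delta_1)\Big)=\delta_1+\frac sn(\sigma-\delta_1)+O(n^{-2}).$$
All the factors are elementary, and $\kappa_n^{*n}\to e^{s(\sigma-\delta_1)}$ in $\ell^1(\Lambda)$. Take $\kappa:=\kappa_n^{*n}$ with $n$ large. ∎

## 3. Proof of the main results

*Proof of Theorem 0.1.* The necessity of amenability follows from (Fa1). Conversely, let $Y$ be an ergodic amenable $G$-space. Apply Lemmas 2.1 and 2.2, and consider the $G$-flow generated by the field (2-3). We will compute its orbit relation on a cross-section.

Let $I$ be the set of irrational numbers in $(0,1)$, and put $S_k:=V_k\times I^d$. We identify $((a,u),g)\in S_k\times G$ with the point over $B_a$ that has $s=0$ and state $(u,g)$.

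Let $z=(a,u)\in S_{k-1}$, $i=i_k$ and $\ell:=\lceil N_k(1-u_i)\rceil$. By Lemma 2.3, the orbit of $(z,g)$ passes to a tube of level $k$ at its $\ell$-th arrival at a crossing of an edge leaving $a$. Let $e$ be this edge and $b$ its end. There are no points $s_{e'}$ on the forward arc of $C_b$ from $t_e$ to $0$. So, by Lemma 2.3(iii), the orbit then reaches $S_k\times G$ with no further change of state. The point reached is
$$(\pi_kz,\ \xi_k(e)g),\qquad \pi_kz=(b,u'),$$
where $u_i'=N_k(1-u_i)-\ell+1$ and $u_j'\in\{u_j,1-u_j\}$ for $j\ne i$.

Thus $\{a\}\times I^d$ is cut in the $i_k$-th direction into $N_k$ equal slabs, indexed by $\ell$. The map $\pi_k$ takes each slab affinely onto a whole cube $\{b\}\times I^d$. Every vertex of $V_k$ has an incoming edge, so $\pi_k:S_{k-1}\to S_k$ is onto.

For $z\in S_0$ put $z_0:=z$ and $z_k:=\pi_kz_{k-1}$. Let $\ell_k$ be the index of the slab containing $z_{k-1}$. Under Lebesgue measure the digits $\ell_k$ are independent and uniformly distributed. They separate points, because each direction is cut infinitely often.

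Write $\ell_k=(w_k-1)m_k+j_k$ with $1\le j_k\le m_k$ and $1\le w_k\le N_k/m_k$. The digits $j_k$ select a path in the diagram, that is, a point $x\in X$. The map $z\mapsto(x,w)$ is an isomorphism mod 0 of $S_0$ onto
$$X\times\prod_{k\ge1}\{1,\dots,N_k/m_k\}$$
with the product of $\mu$ and the uniform measures. In the same way, $z_k$ determines and is determined by $(x_j,w_j)_{j>k}$. The first point of $S_k\times G$ on the forward orbit of $(z,g)$ is $(z_k,f_k(x)g)$.

We claim that two points $(z,g)$ and $(z',g')$ of $S_0\times G$ lie on the same orbit if and only if
$$(x_j,w_j)_{j>k}=(x_j',w_j')_{j>k}\quad\text{and}\quad f_k(x)g=f_k(x')g'\quad\text{for some }k.\tag{3-1}$$
If (3-1) holds, then both points flow to the same point of $S_k\times G$. Conversely, suppose that they are the ends of an orbit segment. The field $W$ vanishes over the complement of the union of the interiors of the tubes. By compactness, the projection of the segment is covered by finitely many tubes. Hence the segment misses $S_k\times G$ for large $k$. Its two ends then have the same first entrance into $S_k\times G$, and this is (3-1).

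Next, almost every point of $P$ lies on an orbit that meets $S_0\times G$. Indeed, by Lemma 2.2(d) almost every point lies over the interior of a tube, say of level $k$. We may assume that it is outside the crossings and has irrational state coordinates, since almost every point of a crossing leaves the crossing in such a state. By Lemma 2.3, its forward orbit meets $S_k\times G$ or $S_{k+1}\times G$. It remains to recall that all the maps $\pi_j$ are onto.

The set $S_0\times G$ is conull in a smooth transversal to the flow. Therefore restriction to it identifies, mod 0 and $G$-equivariantly, the invariant sets of the flow with the invariant sets of the relation (3-1). Such a set does not change when finitely many digits $w_j$ are changed. By the zero-one law it depends only on $(x,g)$. On these coordinates (3-1) is the skew product of the cocycle (2-1). Hence the Mackey range of the flow is $Y$.

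Finally, $N_k/m_k\ge2$ for all $k$. So by (3-1) the orbit of almost every $(z,g)$ meets $S_0\times\{g\}$ infinitely often. The relation (3-1) preserves the product of Lebesgue measure and $\lambda_G$, so the flow is conservative. The last assertion of the theorem now follows from (Fa2). ∎

*Proof of Corollary 0.2.* For the first assertion, regard the cover as a principal bundle, let $Y$ be a point, and use (Fa1). For the second, take $P=M\times G$. A diffeomorphism of $P$ that commutes with $G$ has the form $T_\varphi$ with $T$ and $\varphi$ smooth. The base $T$ is ergodic because $G$ acts ergodically on the ergodic components of $T_\varphi$. ∎

*Proof of Theorem 0.3.* The second assertion follows from (Fa1). Suppose that $G$ is amenable.

Fix a countable dense subset of $L^1(G)$, and let $\mathcal D$ be the countable set of locally constant maps from $\Omega$ to this subset. We regard its elements as functions on $\Omega\times G$. Fix also a probability density $v_0\in L^1(G)$. For $\Phi\in\mathcal D$ and $\mathcal F\in\mathcal{PMF}$ put
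$$\Phi_{\mathcal F}:=\Phi-\Big(\int\Phi\,d(m_{\mathcal F}\times\lambda_G)\Big)v_0 .$$
For each $\mathcal F$, these functions are dense among the functions of integral zero in $L^1(m_{\mathcal F}\times\lambda_G)$. Let $A_n\Phi:=\frac1n\sum_{j=0}^{n-1}\Phi\circ T_\varphi^j$ and
$$U(\Phi,\epsilon):=\big\{\mathcal F:\ \|A_n\Phi_{\mathcal F}\|_{L^1(m_{\mathcal F}\times\lambda_G)}<\epsilon\text{ for some }n\big\}.$$
For fixed $n$, this norm is a continuous function of the $m_{\mathcal F}$-measures of finitely many cylinders. Hence $U(\Phi,\epsilon)$ is open.

We show that $U(\Phi,\epsilon)$ is dense. It suffices to approximate a given curve $a\in\mathcal A$. The function $\Phi_a$ lifts to a bounded locally constant map $\widetilde\Phi:\widetilde\Omega\to L^1(G)$ with $\widetilde\Phi(\gamma\omega)=\gamma\widetilde\Phi(\omega)$. For a probability $\nu$ on $\widetilde\Omega$ put
$$H(\nu):=\int\widetilde\Phi\,d\nu\in L^1(G).$$
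The map $H$ is continuous from the weak topology to the norm topology, and $H(\kappa\nu)=\kappa H(\nu)$ for every probability $\kappa$ on $\Lambda$.

Fix a lift $\tilde a$. The function $v:=H(\nu_{\tilde a})$ has integral $0$, because $\nu_{\tilde a}$ projects to $m_a$. Lemma 2.6 gives a convolution $\kappa$ of elementary probabilities with $\|\kappa v\|_1<\epsilon$. By Lemma 2.5, $\kappa\nu_{\tilde a}\in\mathcal K$. So there are curves $a_n\in\mathcal A$ with lifts such that $\nu^\pm_{\tilde a_n}\to\kappa\nu_{\tilde a}$.

The measure $\kappa\nu_{\tilde a}$ also projects to $m_a$. Hence $m_{a_n}\to m_a$, and $a_n\to a$ in $\mathcal{PMF}$ by (Fa3). Let $\omega$ lie on one of the two periodic orbits of $a_n$. Since the lifts of $a_n$ are closed, the average $(A_{|a_n|}\Phi_a)(\omega,\cdot)$ is a translate of $H(\nu^+_{\tilde a_n})$ or of $H(\nu^-_{\tilde a_n})$, according to the orientation. Consequently
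$$\|A_{|a_n|}\Phi_a\|_{L^1(m_{a_n}\times\lambda_G)}=\tfrac12\|H(\nu^+_{\tilde a_n})\|_1+\tfrac12\|H(\nu^-_{\tilde a_n})\|_1\to\|\kappa v\|_1<\epsilon .$$
The difference $\Phi_{a_n}-\Phi_a$ is a multiple of $v_0$ that tends to $0$. Therefore $a_n\in U(\Phi,\epsilon)$ for large $n$, as desired.

Let $\mathcal F$ belong to the dense $G_\delta$-set $\bigcap_{\Phi\in\mathcal D}\bigcap_{j\ge1}U(\Phi,1/j)$. If $E\subset\Omega\times G$ is $T_\varphi$-invariant, then $\int_E\Phi_{\mathcal F}=\int_EA_n\Phi_{\mathcal F}$ for all $n$. Hence $\int_E\Phi_{\mathcal F}=0$ for all $\Phi\in\mathcal D$. Thus $1_E$ annihilates all functions of integral zero, and $E$ is null or conull. So $T_\varphi$ is ergodic for $m_{\mathcal F}\times\lambda_G$.

In particular, $m_{\mathcal F}$ is ergodic. If it had an atom, it would be carried by a single periodic orbit invariant under reversal. This is impossible, since a nontrivial element of a free group is not conjugate to its inverse. By (Fa3), $\mathcal F$ is $\rho$-ergodic. ∎

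*Proof of Corollary 0.4.* Suppose that $T_\varphi$ is ergodic. Then $G$ is amenable by (Fa1). Let $G_0$ be the closed subgroup generated by the finitely many values of $\varphi$. The map $(x,g)\mapsto G_0g$ is $T_\varphi$-invariant, so $G_0=G$.

Conversely, let $G$ be amenable and topologically generated by $r\ge1$ elements. Take $\Sigma$ of genus $r$ and $Z=\emptyset$. The group $\pi_1(\Sigma)$ maps onto the free group of rank $r$, so there is a homomorphism $\rho:\pi_1(\Sigma)\to G$ with dense image. Theorem 0.3 yields a compact translation surface and a flat $G$-bundle over it on which the lifted vertical flow is ergodic.

The first return map of the vertical flow to a horizontal segment is an exchange of finitely many intervals. Trivialize the flat bundle over this segment. The return arcs that start in one of the intervals sweep out a rectangle, so they have the same holonomy. Hence the return cocycle is a step function, and it is ergodic.

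If $G$ is discrete, the flat bundle is an unbranched cover with deck group $G$, and it is connected by ergodicity. Let $\theta$ be the holomorphic $1$-form that defines the translation structure. Choose a real analytic area form on the surface, and take the vector field whose contraction with this form is $\operatorname{Re}\theta$. This field is real analytic, and it preserves area because $\operatorname{Re}\theta$ is closed. Its nonsingular orbits are the vertical leaves, so its lift to the cover is ergodic. ∎
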